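\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\cs}{\mathcal{S}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\co}{\mathcal{O}(\kappa,\Lambda,V,N)}
\newcommand{\R}{\mathbf{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\wtm}{\widetilde{M}}
\newcommand{\td}{\tilde{d}}
\newcommand{\tv}{\tilde{v}}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\Rc}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{mainone}{Main Theorem 1}
\newtheorem*{maintwo}{Main Theorem 2}
\numberwithin{equation}{section}

\begin{document}
\title[Spectral finiteness without curvature bounds]{Spectral finiteness for orbifolds without curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
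\thanks{{\it Math. Classification:} 58J53 \ 58J50 \ 53C20}
\maketitle

\section*{Introduction}

A recurring problem in spectral geometry is to decide how many topological types can share one Laplace spectrum. For orbifolds the first general results are those of Stanhope \cite{Sta05}. She proved that isospectral orientable orbifolds with a common lower bound on Ricci curvature have finitely many isotropy types. Under a common lower bound on sectional curvature she also bounded the number of singular points, provided these are isolated. The conclusion was later strengthened to finiteness of orbifold diffeomorphism types in dimension two \cite{PS10}, and of orbifold homeomorphism types in every dimension, first for isolated singularities \cite{Pro12} and then in general \cite{Har16}. These papers keep the lower bound on sectional curvature, as does the corresponding theorem for manifolds in \cite{BPP92}. Here we ask: Is a curvature hypothesis needed at all? All orbifolds are taken to be closed and connected.

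Section \ref{background} records the heat invariants we need. Sections \ref{geod} and \ref{two} treat dimension two, where we show that the length of the shortest closed geodesic can be heard when the genus is positive. Section \ref{volume} proves an inequality for the heat kernel, and deduces that in dimension four the spectrum bounds the volumes of small balls from below. Sections \ref{smoothing} and \ref{four} turn this bound into a finiteness theorem. Our two answers follow.

\begin{mainone}
A collection of isospectral orientable Riemannian $2$-orbifolds contains only finitely many orbifold diffeomorphism types.
\end{mainone}

\begin{maintwo}
A collection of isospectral Riemannian $4$-orbifolds with only isolated singularities contains only finitely many orbifold diffeomorphism types. Each member has at most $32c_0$ singular points, where $c_0$ is the constant term of the heat trace.
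\end{maintwo}

In both settings, then, the spectrum alone bounds the isotropy orders and the number of singular points. The bound $32c_0$ is attained by flat orbifolds $T^4/\{\pm1\}$. Main Theorem 2 appears to be new even for manifolds, where it says that \emph{only finitely many smooth closed $4$-manifolds admit a metric with a given spectrum}. The earlier four-dimensional results known to us assume a curvature condition or fix a conformal class; see \cite{BPP92, LW19} and the survey in \cite{LWZ26}. Finiteness for $3$-manifolds was proved recently by Li, Wu and Zhou \cite{LWZ26}.

An orientable orbifold of odd dimension has no isolated singular points. So the curvature hypothesis in Stanhope's second theorem is now removed in every dimension below six. We do not know whether it can be removed in even dimensions $n\ge6$, nor whether her first theorem holds without it for non-isolated singularities. In both cases the heat invariants we use lose their sign.

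Each proof has two steps. The first extracts a noncollapsing statement from the spectrum. In dimension two this comes from the wave trace. We use the idea, found in \cite{LWZ26}, that positivity of the wave amplitude prevents cancellation, however degenerate the closed geodesics are. The length there is below the conjugate radius; our substitute is Lemma \ref{noconj}. In dimension four we use the heat trace, through Theorem \ref{heatineq}.

The second step is geometric. In dimension two it is Gromov's systolic inequality. In dimension four it is Theorem \ref{finite}, a finiteness theorem under an $L^2$ curvature bound and noncollapsing at all small scales. Theorems of this kind were proved with a two-sided Ricci bound in \cite{AC91}, with a lower Ricci bound in \cite{JW24}, and with small total $L^2$ curvature in \cite{Str16}. The possibility of dropping the Ricci bound is raised in \cite{LL25}.

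\section{Spectral Geometry Background}\label{background}

We follow \cite{Sta05} for the basic notions. The isotropy group of a point $p$ is $\Gamma_p$, and a singular point is isolated exactly when $\Gamma_p$ acts freely on the unit sphere. A segment ending at a regular point has no singular point in its interior, and the Bishop--Gromov inequality holds on orbifolds \cite{Bor93}. We write $S$ for scalar curvature, and $0=\lambda_0<\lambda_1\le\cdots$ for the eigenvalues of $-\Delta=-\operatorname{div}\nabla$. The letters $C$ and $c$ denote positive constants that may change from line to line.

Let $K_t(x,y)$ be the heat kernel of $O$ and $Z(t)=\sum e^{-\lambda_jt}$ its trace. Suppose the dimension $n$ is even and the singularities are isolated. By \cite{DGGW08}, as $t\to0$,
\begin{multline}\label{heat}
Z(t)=(4\pi t)^{-n/2}\Big(\vol O+\frac t6\int_OS+\frac{t^2}{360}\int_O\big(5S^2-2|\Rc|^2+2|\Rm|^2\big)+O(t^3)\Big)\\
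+\sum_{p\text{ singular}}\frac1{|\Gamma_p|}\sum_{1\ne\gamma\in\Gamma_p}\frac1{\det(I-\gamma)}+O(t).
\end{multline}
Let $c_0$ be the coefficient of $t^0$. For an orientable $2$-orbifold whose underlying surface has genus $\fg$, and whose cone points have orders $m_i$, the Gauss--Bonnet formula gives
\begin{equation}\label{c0two}
c_0=\frac{1-\fg}3+\sum_i\frac{(m_i-1)^2}{12m_i}.
\end{equation}
The two parts have opposite signs, so cone points can be traded against handles. In dimension four no such trade is possible.

\begin{prop}\label{energy}
A $4$-orbifold with isolated singularities has at most $32c_0$ singular points, and $\int_O|\Rm|^2\le5760\pi^2c_0$.
\end{prop}

\begin{proof}
In terms of the Weyl tensor $W$ and the traceless Ricci tensor $E$, we have $|\Rm|^2=|W|^2+2|E|^2+S^2/6$ and $|\Rc|^2=|E|^2+S^2/4$. Hence
\[
5S^2-2|\Rc|^2+2|\Rm|^2=2|W|^2+2|E|^2+\tfrac{29}6S^2\ge|\Rm|^2 .
\]
Also $0<\det(I-\gamma)\le16$, so each singular point contributes at least $1/32$ to $c_0$. Both claims follow from \eqref{heat}.
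\end{proof}

\section{Closed Geodesics on 2-Orbifolds}\label{geod}

In this section and the next, $O$ is an orientable $2$-orbifold. If its underlying surface has positive genus, then
\[
O=M/G=\wtm/\Gamma,
\]
where $M$ is a closed orientable surface, $G$ is finite, and the universal cover $\wtm$ is diffeomorphic to the plane \cite[\S2]{Sco83}. Both groups act by orientation preserving isometries. We assume for now that we are in this case.

\begin{defn}
A closed geodesic of length $l>0$ in $O$ is a unit speed geodesic $\xi:\R\to\wtm$ together with $\gamma\in\Gamma$ such that $\xi(s+l)=\gamma\xi(s)$ for all $s$. The infimum of these lengths is denoted by $\ell=\ell(O)$.
\end{defn}

An element $\gamma$ of infinite order has no fixed point. By cocompactness its displacement function has a positive minimum, which is the length of a closed geodesic. Thus
\begin{equation}\label{displace}
d(x,\gamma x)\ge\ell\qquad\text{for all }x\in\wtm\text{ and all }\gamma\text{ of infinite order.}
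\end{equation}
The infimum $\ell$ is positive and attained. Indeed, along a minimizing sequence we may assume that $\gamma$ is constant and that $\xi'(0)$ converges. If the lengths tended to zero then $\gamma$ would fix a unit vector, so $\gamma=1$, and $\wtm$ would have arbitrarily short closed geodesics.

\begin{lemma}\label{noconj}
A closed geodesic of length $\ell$ has no pair of conjugate points.
\end{lemma}

\begin{proof}
A closed geodesic with conjugate points can be shortened by pushing it to whichever side we choose. To see this, let $\mathcal K$ be the Gauss curvature along it. The lowest periodic eigenvalue of $-d^2/ds^2-\mathcal K$ is negative, since otherwise Sturm comparison with its positive eigenfunction would prevent a Jacobi field from vanishing twice. As $\gamma$ preserves orientation, this eigenfunction defines the required variation.

Suppose $(\xi,\gamma)$ has length $\ell$ and has conjugate points. By \eqref{displace} and the previous paragraph, $\gamma$ has finite order $k\ge1$. So $\xi$ is a closed curve in the plane $\wtm$, of prime length at most $k\ell$, with finitely many transverse self-intersections.

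Let $U$ be the unbounded component of the complement of $\xi$, and let $\overline U$ be its completion in the path metric. This is a half-open annulus. Its boundary is piecewise geodesic, with interior angle less than $\pi$ at each corner. The winding number of $\xi$ vanishes on $U$ and jumps across each arc of $\xi$, so no arc borders $U$ on both sides. Hence $\partial\overline U$ has length at most $k\ell$. A periodic orientation preserving homeomorphism of the disc $\overline U\cup\{\infty\}$ is conjugate to a rotation, so $\langle\gamma\rangle$ acts freely on $\overline U$. The quotient $A$ is a half-open annulus with locally convex boundary of length at most $\ell$.

The curve $\partial A$ can be shortened within $A$. If it has a corner, we cut the corner. If not, it is a closed geodesic covered by $\xi$, and we push it inward.

Now minimize length among the loops in $A$ that are freely homotopic to $\partial A$. The competitors lift to closed curves of length at most $k\ell$ that wind around $\xi$. They stay in a compact set because, by cocompactness, every ball of radius $k\ell$ in $\wtm$ contracts inside a concentric ball of fixed radius. So a shortest loop exists. It is a smooth geodesic since $\partial A$ is locally convex, and it gives a closed geodesic of $O$ shorter than $\ell$. This is a contradiction.
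\end{proof}

\section{Spectral Bounds on 2-Orbifolds}\label{two}

The wave trace of $O$ is the distribution $W(t)=\sum_je^{-it\sqrt{\lambda_j}}$. No nondegeneracy is assumed in the next statement.

\begin{prop}\label{hear}
If the underlying surface of $O$ has positive genus, then $\ell(O)$ is the smallest positive point of the singular support of $W$.
\end{prop}

\begin{proof}
Let $\Phi^t$ be the geodesic flow of $M$ and let $w(t,x,y)$ be the kernel of $e^{-it\sqrt{-\Delta}}$ on $M$. Then
\[
W(t)=\frac1{|G|}\sum_{\gamma\in G}\int_Mw(t,\gamma y,y)\,dy .
\]
By the wave front calculus \cite{DG75}, the singularities of the $\gamma$-term at a time $t>0$ come only from unit vectors $v$ with $\Phi^tv=\gamma_*v$. Hence $W$ is smooth on $(0,\ell)$.

Fix $\gamma$, and let $F$ be the compact set of unit vectors with $\Phi^\ell v=\gamma_*v$. Write the identity as a finite sum of classical pseudodifferential operators of order zero. We take one of them microsupported away from $F$, so that its contribution is smooth near $\ell$. Each of the others, $B$, has principal symbol $b\ge0$ and is microsupported near some $v\in F$.

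By Lemma \ref{noconj} there is no conjugate point along the geodesic of $v$. So the nearby geodesics are parametrized by their endpoints $y$ and $x$, and have a smooth length $\varphi(x,y)$. For $t$ near $\ell$, Hadamard's construction gives the kernel of $e^{-it\sqrt{-\Delta}}B$, up to a smooth error, as
\[
e^{-i\pi/4}\int_0^\infty e^{i\sigma(\varphi(x,y)-t)}\big(a(x,y)\sigma^{1/2}+a'(t,x,y,\sigma)\big)\,d\sigma .
\]
Here $a'$ is a symbol of order $-1/2$, and $a=(2\pi)^{-3/2}J^{-1/2}b\ge0$, where $J>0$ is the Jacobi field along the geodesic from $y$ to $x$ with $J(0)=0$ and $J'(0)=1$. The phase $e^{-i\pi/4}$ is that of the Euclidean plane. It changes only at conjugate points, so it is the same for every $B$ and $\gamma$.

Push the measure $2\pi|G|^{-1}a(\gamma y,y)\,dy$ forward to $\R$ by $y\mapsto\varphi(\gamma y,y)$, and sum over $B$ and $\gamma$. The result is a finite positive measure $\mu$. For a real cutoff $\chi$ supported near $\ell$, and $\tau\to+\infty$,
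\[
\int\chi(t)e^{i\tau t}W(t)\,dt=e^{-i\pi/4}\tau^{1/2}\int e^{i\tau t}\chi(t)\,d\mu(t)+O(\tau^{-1/2}).
\]
Suppose $W$ is smooth near $\ell$. Then the Fourier transform of the real measure $\chi\mu$ is $O(|\tau|^{-1})$. So $\mu$ has an $L^2$ density near $\ell$, and $\mu[\ell-\ve,\ell+\ve]=o(\sqrt\ve)$.

On the other hand, along a shortest closed geodesic the function $\varphi(\gamma y,y)$ equals $\ell$, and its differential vanishes by the first variation formula. It is therefore within $\ve$ of $\ell$ on a strip of width $c\sqrt\ve$. For some $B$ we have $a>0$ along an arc of this geodesic. Hence $\mu[\ell-\ve,\ell+\ve]\ge c\sqrt\ve$, a contradiction.
\end{proof}

\begin{mainone}
A collection of isospectral orientable Riemannian $2$-orbifolds contains only finitely many orbifold diffeomorphism types.
\end{mainone}

\begin{proof}
The members share their area and $c_0$. By Proposition \ref{hear}, those of positive genus also share $\ell$. A noncontractible loop in the underlying surface represents an element of infinite order in $\Gamma$, because the fundamental group of that surface is a torsion free quotient of $\Gamma$. By \eqref{displace} such a loop has length at least $\ell$. For $\fg\ge2$, Gromov's systolic inequality \cite{Gro83} now gives
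\[
\frac{\fg}{(\log\fg)^2}\le C\,\frac{\vol O}{\ell^2}
\]
with $C$ universal. (The cone points can be rounded off with an arbitrarily small change of area and systole.) So $\fg$ is bounded. Then \eqref{c0two} bounds the number and the orders of the cone points. These data determine the orbifold diffeomorphism type; see \cite{PS10}.
\end{proof}

\section{Obtaining the Volume Bound}\label{volume}

The following inequality holds in every dimension and at every time. Its first term agrees with the heat expansion, and no geometric constant enters its second term.

\begin{theorem}\label{heatineq}
For every Riemannian $n$-orbifold $O$ and every $T>0$,
\[
\int_O\log\big((4\pi T)^{n/2}K_T(x,x)\big)\,dx\ \ge\ \frac T6\int_OS-\frac{T^2}{120}\int_O|\Rc|^2 .
\]
\end{theorem}

The proof begins with the entropy calculation of \cite{Ni04}. The tensor $A_t$ below is the Fisher metric of the heat kernel, and pointwise forms of our use of Jensen's inequality appear in \cite{CK26, Ge26}.

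\begin{proof}
Put $V=\vol O$ and $f=-\log K_t(x,y)$. Spatial derivatives are taken in $y$. Define
\[
\mathcal N(t)=\iint fK_t\,dx\,dy,\qquad I(t)=\mathcal N'(t)=\iint|\nabla f|^2K_t\,dx\,dy .
\]
We first record the behavior of $\mathcal N$ as $t\to0$. By Jensen's inequality,
\[
\int fK_t\,dy\le\frac1{4t}\int d(x,y)^2K_t\,dy+\log\int e^{-d(x,y)^2/4t}\,dy .
\]
The parametrix of \cite{DGGW08} bounds the first term by $n/2+o(1)$. Bishop's inequality bounds the second by $\frac n2\log(4\pi t)+o(1)$. Both bounds are uniform in $x$, so
\begin{equation}\label{entropy}
\mathcal N(t)\le\tfrac{nV}2\log(4\pi et)+o(1).
\end{equation}
Also $K_t\le Ct^{-n/2}$ gives $\int_t^1I\le C+C\log(1/t)$, so $\liminf_{t\to0}t^2I(t)=0$. The constants in this paragraph depend on $O$, but they will disappear.

Bochner's formula gives
\[
I'=-2\iint\big(|\nabla^2f|^2+\Rc(\nabla f,\nabla f)\big)K_t\,dx\,dy .
\]
Differentiating $\int K_t(x,y)\,dx=1$ twice in $y$ shows that
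\[
A_t(y):=\int\nabla f\otimes\nabla f\,K_t\,dx=\int\nabla^2f\,K_t\,dx .
\]
By Jensen's inequality in $x$, we get $I'\le-2\int(|A_t|^2+\langle\Rc,A_t\rangle)$. Write $A_t=g/2t+h$ and $J=\int\tr h=I-nV/2t$. Then
\[
J'\le-\frac2tJ-\frac1t\int S-2\int\big(|h|^2+\langle\Rc,h\rangle\big)\le-\frac2tJ-\frac1t\int S+\frac12\int|\Rc|^2 .
\]
Multiplying by $t^2$ and integrating from $0$ gives
\begin{equation}\label{fisher}
I(t)\le\frac{nV}{2t}-\frac12\int S+\frac t6\int|\Rc|^2 .
\end{equation}

We now pass to the diagonal. Fix $\ve<T/2$. For $\ve\le s<T$ put
\[
u=T-s,\qquad a=\frac{T-2\ve}{(T-\ve)^2},\qquad\sigma(s)=u-au^2,\qquad H(s)=\iint K_{\sigma(s)}\log K_s\,dx\,dy .
\]
Since $\sigma(\ve)=\ve$ we have $H(\ve)=-\mathcal N(\ve)$. As $s\to T$, we have $H(s)\to\int\log K_T(x,x)\,dx$. Integrating by parts and completing the square,
\[
H'=\iint K_\sigma\Big(|\nabla\log K_s|^2-(1+\sigma')\langle\nabla\log K_s,\nabla\log K_\sigma\rangle\Big)\ge-a^2u^2I(\sigma).
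\]
Insert \eqref{fisher} and integrate over $0<u<T-\ve$. As $\ve\to0$,
\[
\int\frac{a^2u^2}\sigma\,du=\log\frac T\ve-1+o(1),\qquad\int a^2u^2\,du\to\frac T3,\qquad\int a^2u^2\sigma\,du\to\frac{T^2}{20}.
\]
Together with \eqref{entropy}, these give the theorem.
\end{proof}

\begin{prop}\label{noncollapse}
Let $O$ be a $4$-orbifold with isolated singularities. There is $\kappa>0$, depending only on the spectrum of $O$, such that $\vol B(x,r)\ge\kappa r^4$ for all $x\in O$ and $r\le1$.
\end{prop}

\begin{proof}
All constants in this proof depend only on the spectrum. Let $t\le1$ and $k(x)=(4\pi t)^2K_t(x,x)$. By \eqref{heat},
\[
\int_Ok=(4\pi t)^2Z(t)\le\vol O+\frac t6\int_OS+Ct^2 .
\]
Subtracting Theorem \ref{heatineq} and using Proposition \ref{energy}, we find $\int(k-1-\log k)\le Ct^2$. The integrand is nonnegative, and is at least $k/3$ where $k\ge4$. So for every open set $\Omega$,
\begin{equation}\label{local}
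\int_\Omega K_t(x,x)\,dx\le C_0+t^{-2}\vol\Omega .
\end{equation}

Let $\kappa$ be the infimum of $r^{-4}\vol B(x,r)$ over $x\in O$ and $r\le1$. It is positive, and we may assume $2\kappa<\vol O$. Choose $\Omega=B(p,R)$ with $R\le1$ and $\vol\Omega\le2\kappa R^4$. Fix an integer $q>e(C_0+1)$, and then an integer $j$ with $2^{j-1}>2(2qj)^4$. Put $r=R/(2qj)$.

Since $\Omega\ne O$, there is a segment of length $R$ starting at $p$. Along it we place $q$ disjoint balls $B(x_i,jr)\subset\Omega$. We have
\[
\frac{\vol B(x_i,jr)}{\vol B(x_i,r)}\le2(2qj)^4<2^{j-1}.
\]
So for some $1\le l<j$, depending on $i$, we have $\vol B(x_i,(l+1)r)\le2\vol B(x_i,lr)$. The linear cutoff between these two balls has Rayleigh quotient at most $r^{-2}$.

Normalizing these cutoffs gives orthonormal functions $f_1,\dots,f_q$ supported in $\overline\Omega$. For $t=r^2$, Jensen's inequality gives $(f_i,e^{t\Delta}f_i)\ge1/e$. Hence \eqref{local} yields $q/e\le C_0+2\kappa(2qj)^4$, and so $2\kappa\ge(2qj)^{-4}$.
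\end{proof}

Letting $r\to0$ at a singular point gives $|\Gamma_p|\le\pi^2/2\kappa$. With Proposition \ref{energy}, this already establishes both of Stanhope's conclusions for these orbifolds.

\section{Smoothing the Metric}\label{smoothing}

Let $\co$ be the collection of Riemannian $4$-orbifolds with at most $N$ singular points such that
\[
\vol O\le V,\qquad\int_O|\Rm|^2\le\Lambda,\qquad\vol B(x,r)\ge\kappa r^4\quad(x\in O,\ r\le1).
\]
We will replace the metric of such an orbifold by one that is almost flat on the scale of the distance to a few points.

\begin{defn}\label{structure}
A $(c,\eta,m)$-structure on a $4$-orbifold consists of a Riemannian metric, at most $m$ points $p_a$ that include all singular points, and numbers $r_a>0$. With $\rho(x)=\min_a(d(x,p_a)+r_a)$, we require
\begin{enumerate}
\item $|\nabla^i\Rm|\le\eta\rho^{-2-i}$ for $0\le i\le1/\eta$, and
\item $\vol B(x,r)\ge cr^4$ for all $x$ and all $r\le c\rho(x)$.
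\end{enumerate}
\end{defn}

\begin{prop}\label{smooth}
There is $c=c(\kappa)>0$ with the following property. For every $\eta>0$ there is $m=m(\eta,\kappa,\Lambda,V,N)$ such that every orbifold in $\co$ admits a $(c,\eta,m)$-structure.
\end{prop}

We use the inductive construction of local Ricci flows in \cite{Hoc16, ST21}. Smoothing by Ricci flow under small curvature concentration is studied in \cite{CCL22, LL25}, assuming a bound on the entropy or the Sobolev constant. We have no such bound, and Lemma \ref{persist} takes its place.

A subscript $t$ refers to the metric $g(t)$ of a Ricci flow on a $4$-manifold, which need not be complete. We need three facts, in which all constants are universal.

\begin{enumerate}
\item[(R1)] If $|\Rm|\le\alpha/t$ on a relatively compact ball $B_0(x,r)$, with $\alpha$ sufficiently small, then the sets $\{y:d_t(x,y)+\sqrt t<r\}$ decrease as $t$ increases \cite[Lemma 2.2]{ST21}.
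\item[(R2)] If $|\Rm|\le b^{-2}$ for a metric $g$, then on the set of points $x$ for which $B(x,2b)$ is relatively compact there is a Ricci flow that starts at $g$, exists for time $cb^2$, and has $|\Rm|\le Cb^{-2}$. This combines \cite[Lemma 6.2]{Hoc16} with \cite{Shi89}; see \cite[\S4]{ST21}.
\item[(R3)] If $|\Rm|\le\beta/t$, with $\beta\le1$, on $B_{t/2}(x,\sqrt t)\times[t/2,t]$, and this ball is relatively compact, then $|\nabla^i\Rm|(x,t)\le C_i\beta t^{-1-i/2}$ \cite{Shi89}.
\end{enumerate}

\begin{lemma}\label{persist}
Suppose $B=B_0(x,4R)$ is relatively compact and $|\Rm|\le\alpha/t$ on $B\times(0,T]$, with $\alpha\le1$ as in {\rm(R1)}. Let $B'=\{d_T(x,\cdot)+\sqrt T<3R\}$. Then
\[
\int_{B'}|\Rm|^2dv_T\le C\int_B|\Rm|^2dv_0+C\Big(\sqrt\alpha+\frac T{R^2}\Big)\sup_{t\le T}\int_B|\Rm|^2dv_t .
\]
\end{lemma}

\begin{proof}
Put $w=T|\Rm|$, so that $(\partial_t-\Delta)w\le Cw^2/T$ weakly and $w\le\alpha T/t$. The convex increasing function $F(w)=(1+w^2)^{3/4}-1$ satisfies
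\[
F\le w^2,\qquad F'^2/F''\le3w^2,\qquad w^2F'+wF\le3w^{5/2},
\]
and $F\ge w^2/2$ for $w\le1$. Let $\phi=\min\{1,(4-(d_t(x,\cdot)+\sqrt t)/R)_+\}$. By (R1), $\phi$ is supported in $\overline B$ and is nonincreasing in $t$. Also $|\nabla\phi|\le1/R$. Using $\partial_tdv=-S\,dv$ and integrating by parts,
\[
\frac d{dt}\int\phi^2F\le\int|\nabla\phi|^2\frac{F'^2}{F''}+\frac CT\int\phi^2w^{5/2}\le C\Big(\frac1{R^2}+\sqrt{\frac\alpha{Tt}}\Big)\int_Bw^2 .
\]
Integrate over $[0,T]$, and note that $w\le1$ at time $T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}]
We will choose a large universal $L$, then a small universal $\alpha$ with $4\alpha L^2\le1$, then a large $A=A(\kappa)$, and last a small $\ve=\ve(\kappa,\eta)$.

\smallskip
\noindent\emph{Choice of the points.}
Let $e(x)$ be the largest $r\le1$ with $\int_{B(x,r)}|\Rm|^2\le\ve$. This function is positive and $1$-Lipschitz. Choose disjoint balls $B(p_a,r_a)$ with $r_a=e(p_a)$, taking at each stage the smallest one available. Each has curvature integral $\ve$ or radius $1$, so there are at most $\Lambda/\ve+V/\kappa$ of them. Every ball $B(x,e(x))$ meets a chosen ball that is no larger. Add the singular points to the list, each with $r_a=s_0$. The number $s_0$ will be very small, and may depend on $O$. The resulting function $\rho$ is $1$-Lipschitz and satisfies
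\[
\rho\le3e\le3 .
\]

\smallskip
\noindent\emph{Construction of the flow.}
Put $s_k=2^ks_0$ for $k\in\mathbf Z$. By induction on $k$ we extend a Ricci flow with $g(0)=g$ to $\{\rho>\frac34As_k\}\times[0,s_k^2]$, with $|\Rm|\le\alpha/t$. We also require, for $\rho(x)>As_k$ and $t\le s_k^2$, that
\begin{enumerate}
\item[(a)] $\int_{B_0(x,Ls_k)}|\Rm|^2dv_t\le C_1(\ve+e^{-c_1\rho(x)/s_k})$,
\item[(b)] $|d_t(x,y)-d_0(x,y)|\le s_k/2$ for $y\in B_0(x,10Ls_k)$,
\item[(c)] $\vol_tB_t(x,s_k)\ge\kappa s_k^4/32$.
\end{enumerate}
Here $C_1\ge1$ and $c_1$ are universal. We take $A$ and $\ve$ so that the right side of (a) is at most $1$.

For $k\le0$ we use the short time Ricci flow on all of $O$ \cite{KL14}. If $s_0$ is small enough, all the requirements hold by smoothness, and moreover $t|\Rm|\le\ve$ for $t\le s_0^2$.

Assume the requirements up to some $k\ge0$. Write $s=s_k$ and $R=2Ls$. The set $\{\rho>\frac34As\}$ contains no singular points. Apply (R2) to $g(s^2)$ with $b=s/\sqrt\alpha$. By (R1), for large $A$ this continues the flow on $\{\rho>As\}$ up to time $4s^2$, with $|\Rm|\le C\alpha/t$. During $[s^2,4s^2]$ lengths change by a factor of at most $1.1$. Below we work at points with $\rho>\frac54As$. All balls about them have radius at most $100R$, which is small compared with $As$.

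By (b), $B_0(x,4R)\subset B_{s^2}(x,5R)$. The curvature of $g(s^2)$ is at most $R^{-2}$. So Bishop--Gromov and (R1) show that $B_0(x,4R)$ is covered by a universal number of balls $B_0(y,R/2)$ with $y\in B_0(x,4R)$. They also show that its volume is at most $CR^4$ for $t\ge s^2$. Define
\[
E(x)=\sup_{t\le4s^2}\int_{B_0(x,R)}|\Rm|^2dv_t .
\]
Then $E\le C$, with $C$ universal. For $t\le s^2$ this follows from (a) and the covering, and for $t\ge s^2$ from the curvature bound.

For every $T\le4s^2$, the set $B'$ of Lemma \ref{persist} contains $B_0(x,R)$, by (b). Since $4R\le e(x)$, the lemma and the covering give
\[
E(x)\le C\ve+C(\sqrt\alpha+L^{-2})\sup_{B_0(x,4R)}E\le C\ve+\frac12\sup_{B_0(x,4R)}E .
\]
This fixes $L$ and $\alpha$. Where $\rho(x)>\frac43As$ we can iterate this inequality at least $c\rho(x)/s$ times, which proves (a) for $k+1$. It follows that if $\rho(x)>\frac32As$ and $t\le4s^2$, then
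\[
\int_{B_0(x,20R)}|\Rm|^2dv_t\le\theta:=C(\ve+e^{-cA}).
\]

Next we convert this into a pointwise bound. Let $y\in B_0(x,15R)$ and $t\le4s^2$. Property (c) for the indices up to $k$, with Bishop--Gromov, gives $\vol_tB_t(y,r)\ge c\kappa r^4$ for $r\le\sqrt t$. Put $\lambda=t|\Rm|(y,t)$. By (R3), $t|\Rm|\ge\lambda/2$ on $B_t(y,c\lambda\sqrt t)$. Therefore
\begin{equation}\label{pointwise}
\big(t|\Rm|(y,t)\big)^6\le C(\kappa)\int_{B_t(y,\sqrt t)}|\Rm|^2dv_t .
\end{equation}
For small $\theta$ this restores the bound $|\Rm|\le\alpha/t$ on $\{\rho>\frac32As\}$, as required for $k+1$.

To prove (b), let $y\in B_0(x,10R)$. As long as $d_t(x,y)\le11R$, divide a $g(t)$-segment from $x$ to $y$ into $q\le CR/\sqrt t$ arcs, all but one of length $\sqrt t$ and that one no longer. Apply \eqref{pointwise} at the point of largest curvature on each arc. The balls involved have bounded overlap because the segment is minimizing. By H\"older's inequality,
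\[
\Big|\frac d{dt}d_t(x,y)\Big|\le C(\kappa)\,t^{-1/2}q^{5/6}\theta^{1/6}\le C(\kappa)\,R^{5/6}\theta^{1/6}t^{-11/12}.
\]
This is integrable at $t=0$, so $|d_t-d_0|\le C(\kappa)\theta^{1/6}R\le s$ when $\theta$ is small. Thus (b) holds for $k+1$.

Finally, $B_t(x,2s)\supset B_0(x,s)$ by (b), and $\big|\frac d{dt}(\vol_tB_0(x,s))^{1/2}\big|\le C\sqrt\theta$. Since $\vol_0B_0(x,s)\ge\kappa s^4$, we obtain (c) for $k+1$ when $\theta$ is small. This fixes $A$ and completes the induction.

\smallskip
\noindent\emph{Gluing.}
Take an integer $j$ with $2^j\ge100A$, and cover $O$ by the sets
\[
W_k=\{2^{j-1}s_k<\rho<2^{j+1}s_k\}.
\]
Near $W_k$, and for $t\le s_{k+1}^2$, property (a) and \eqref{pointwise} give
\[
t|\Rm|\le\beta:=C(\kappa)(\ve+e^{-c2^j})^{1/6}.
\]
For $k<0$ this holds by the choice of $s_0$. By (R3), the $i$th derivatives of $g(s_{k\pm1}^2)-g(s_k^2)$ are at most $C_i\beta s_k^{-i}$ on $W_k$.

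The metric $g(s_k^2)$ has bounded geometry at scale $s_k$. By (b), the overlaps of the $W_k$ are wider than this scale. So there is a subordinate partition of unity $\chi_k$ with $|\nabla^i\chi_k|\le C_is_k^{-i}$, where $C_i$ may now depend on $\kappa$. The metric $\hat g=\sum\chi_kg(s_k^2)$ then satisfies
\[
|\nabla^i\Rm(\hat g)|\le C_i\,\beta\,2^{(j+1)(2+i)}\rho^{-2-i}.
\]
For any finite range of $i$, the coefficients become as small as we like if we take $j$ large and then $\ve$ small.

Given $x\in W_k$, let $l>k$ be the largest index with $As_l<\rho(x)$. On $B_0(x,3s_l)$ the metrics $\hat g$ and $g(s_k^2)$ give lengths that agree within a factor $1.1$. Apply (b) and (c) with index $l$ at time $s_k^2$. Property (b) shows that $\hat d(x,y)\le\rho(x)$ whenever $d(x,y)<\rho(x)/4A$. Property (c), with Bishop--Gromov, shows that the $\hat g$-balls about $x$ of radius $r\le\rho(x)/2A$ have volume at least $c\kappa r^4$.

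Let $\hat\rho=\min_a(\hat d(\cdot,p_a)+r_a)$. Along a $g$-segment from $p_a$ to $x$ that realizes $\rho(x)$, the function $\rho$ grows at unit speed. Divide this segment into steps of length $\rho/5A$. Summing a geometric series gives $\hat\rho\le C(\kappa)\rho$. So $\hat g$, with the same $p_a$ and $r_a$, is a $(c,\eta,m)$-structure, where $m\le\Lambda/\ve+V/\kappa+N$.
\end{proof}

\section{Spectral Bounds on 4-Orbifolds}\label{four}

It remains to count the orbifolds that carry such a structure. As in \cite{AC91}, we divide them into necks and pieces of bounded geometry. Without a Ricci bound there is no volume comparison to limit the number of pieces, so we count them with an integral identity instead.

We use the Cheeger--Gromov compactness theorem for orbifolds \cite[\S4]{KL14} in its local form. It says that balls with a lower volume bound and uniform bounds on $\nabla^i\Rm$, for $i\le k$, subconverge in $C^{k-1}$ on smaller balls.

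\begin{prop}\label{necks}
For every $c>0$ there is $\eta>0$ such that, for each $m$, the $4$-orbifolds admitting a $(c,\eta,m)$-structure have finitely many orbifold diffeomorphism types.
\end{prop}

\begin{proof}
Constants depend only on $c$ unless we say otherwise. Let $\td$ and $\tv$ be the distance and volume of $\rho^{-2}g$, and put $h=\log\rho$. By Definition \ref{structure}, a $\td$-ball of given radius has bounded geometry after rescaling. In particular it has bounded $\tv$-volume and contains boundedly many $1$-separated points. Let $P_1$ and $P_2$ be the closed $\td$-neighborhoods of $\{p_a\}$ of radii $1/\eta$ and $2/\eta$.

\smallskip
\noindent\emph{An almost positive measure.}
Since $|\nabla\rho|=1$ almost everywhere, the distribution $\nu=\frac12\Delta(\rho^{-2})$ satisfies
\[
\nu=(3-\rho\Delta\rho)\,\tv,\qquad\nu(\zeta)=\int\rho^{-3}\langle\nabla\zeta,\nabla\rho\rangle\,dv
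\]
for Lipschitz $\zeta$.

Let $x\notin P_1$, and take a segment from $p_a$ to $x$ that realizes $\rho(x)$. At arclength $u$ along it we have $\rho=r_a+u$. Hence $r_a\le e^{-1/\eta}\rho(x)$, and $|\Rc|\le C\eta u^{-2}$ along the segment. The second variation formula with linear test fields gives $\rho\Delta\rho\le3+C\eta$ in the barrier sense. Therefore
\[
\nu_+:=\nu+C\eta\,\tv
\]
is a positive measure on $O-P_1$.

Consider a sequence of structures with $\eta_i\to0$, and points $x_i\notin P_2$. Rescale so that $\rho(x_i)=1$. A subsequence converges smoothly on $\td$-balls to a connected flat manifold $X$. It carries a limit function $\rho$ for which $\rho^{-2}g$ is complete and $\nu\ge0$. The segments above pass to the limit, so again $|\nabla\rho|=1$ almost everywhere.

On an open subset of $X$ where $\nu=0$, the function $\rho^{-2}$ is harmonic, hence smooth. There $\Delta\rho^2=8$, and Bochner's formula gives $\nabla^2\rho^2=2g$. So the metric is conical, and the level sets of $\rho$ have constant curvature $\rho^{-2}$. If $\nu=0$ on all of $X$, then $X$ is a cone $(\R^4-\{0\})/\Gamma$ and $\rho=|y|$.

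\smallskip
\noindent\emph{Neck points.}
Off $P_1$ the injectivity radius is at least a fixed multiple of $\rho$. Define a smooth substitute $\sigma$ for $h$ there by
\[
e^{\sigma(x)}=\int\rho(y)^{-3}\,\psi\big(d(x,y)/\rho(y)\big)\,dy .
\]
Here $\psi\ge0$ is smooth, is constant near $0$, and has support small compared with that multiple. By symmetry we can normalize $\psi$ so that $\sigma=h$ on the cones above. We have $|\nabla^i\sigma|\le C\rho^{-i}$ for $1\le i\le3$, so $\sigma$ converges in $C^2$ in the limits just described.

The \emph{leaf} through $x$ is the component of the level set of $\sigma$ that contains $x$. Call $x\notin P_2$ a \emph{neck point} if its leaf is diffeomorphic to a spherical space form, has $\td$-diameter less than $4$, and satisfies $|\sigma-h|<\frac1{10}$ and $\rho|\nabla\sigma|>\frac12$ at every point. Let $\cb$ be the set of all other points, so that $\cb\supset P_2$.

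If the limit $X$ is a cone, then $x_i$ is a neck point for large $i$. Arguing by contradiction, we therefore find $L$ and $c_2>0$ such that, for all small $\eta$,
\begin{equation}\label{defect}
\nu_+\big(\{\td(x,\cdot)<L\}\big)\ge c_2\qquad\text{for all }x\in\cb-P_2 .
\end{equation}

The union of the leaves at $\td$-distance more than $L+10$ from $\cb$ is open. Each of its components is the product of a spherical space form with an interval $(a,b)$, with $\sigma$ as the projection. Call a component a \emph{tube} if $b-a>20$. Following $\nabla\sigma$ shows that every point outside the middle parts $\{a+5<\sigma<b-5\}$ of the tubes lies within distance $L'=L+60$ of $\cb$.

\smallskip
\noindent\emph{Tubes contribute almost nothing negative.}
Fix a smooth $\psi_0\ge0$ with support in $(-1,1)$ and integral $1$. On a tube $T$, for $a+3\le u\le b-3$, put
\[
\Phi(u)=\int_T\psi_0(h-u)\,d\tv .
\]
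Then $\Phi\le C$. Restricting the test function to $T$, we have
\begin{equation}\label{flux}
\Phi'(u)=-\nu\big(\psi_0(h-u)\big)\le C\eta .
\end{equation}
We claim that, given $\delta>0$, if $\eta$ is small then
\begin{equation}\label{nodrift}
\Phi(b-3)\le\Phi(a+3)+\delta,
\end{equation}
however long the tube is.

Suppose this fails along a sequence with $\eta_i\to0$. We may assume that $\Phi_i(a_i+3)$ converges to some $\Phi_0$. Choose $\Phi_*\in(\Phi_0,\Phi_0+\delta)$ that is an irrational multiple of $\pi^2$. Let $u_i$ be the first parameter at which $\Phi_i=\Phi_*$. By \eqref{flux}, $u_i-a_i\to\infty$.

Take a limit based on the leaf $\sigma=u_i$, shifting the parameter by $u_i$. The limit function $\Phi$ is nonincreasing on $(-\infty,0]$. It is at most $\Phi_*$ there, and equals $\Phi_*$ at $0$. So it is constant, and $\nu=0$ on the part of the limit tube where $h<-1$. That part is therefore conical over a closed manifold of curvature one, whose volume is $\Phi_*$. But such a volume is a rational multiple of $\pi^2$. This proves \eqref{nodrift}.

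\smallskip
\noindent\emph{Counting.}
Take maximal $1$-separated subsets of $\cb-P_2$ and of $P_2$, with $q$ and $q_0$ points respectively. The number $q_0$ is bounded in terms of $c$, $\eta$ and $m$. The $L'$-neighborhood of $\cb$ has $\tv$-volume at most $C(q+q_0)$. There are at most $C(q+q_0)$ tubes, since each contains a unit ball in that neighborhood.

Let $\zeta:O\to[0,1]$ be $1$-Lipschitz for $\td$, equal to $0$ near $P_1$, and equal to $1$ at distance more than $2$ from $P_1$. Then $|\nu(\zeta)|\le Cq_0$. Let $\chi$ equal $\int_{a+3}^{b-3}\psi_0(h-u)\,du$ on each tube, and $0$ elsewhere. By \eqref{flux} and \eqref{nodrift}, each tube contributes at least $-\delta$ to $\nu(\chi)$.

The function $\zeta-\chi$ is nonnegative and is supported in the $L'$-neighborhood of $\cb$. It equals $1$ on the balls in \eqref{defect} about our $q$ points, and these balls have bounded overlap. Hence
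\[
Cq_0\ge\nu(\chi)+\nu(\zeta-\chi)\ge\frac{c_2q}C-C(\delta+\eta)(q+q_0).
\]
Choosing $\delta$ and then $\eta$ small, in terms of $c$ alone, gives $q\le Cq_0$.

Now remove the middle parts of the tubes from $O$. What remains is a compact orbifold with boundary, covered by boundedly many unit $\td$-balls. So it has boundedly many components, and after rescaling each has bounded diameter and a neighborhood of bounded geometry. The boundary consists of level sets of $\sigma$, near which $\sigma$ has bounded derivatives and gradient bounded below. By the compactness theorem, the components have finitely many orbifold diffeomorphism types.

The tubes are products, so $O$ is recovered by identifying boundary components in pairs. Every diffeomorphism of a three-dimensional spherical space form is isotopic to an isometry \cite{McC02}. So there are only finitely many such identifications up to isotopy, and the proposition follows.
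\end{proof}

Take $c$ from Proposition \ref{smooth}, then $\eta$ from Proposition \ref{necks}, and then $m$ from Proposition \ref{smooth}. This proves the following.

\begin{theorem}\label{finite}
The collection $\co$ contains only finitely many orbifold diffeomorphism types.
\end{theorem}

\begin{maintwo}
A collection of isospectral Riemannian $4$-orbifolds with only isolated singularities contains only finitely many orbifold diffeomorphism types. Each member has at most $32c_0$ singular points, where $c_0$ is the constant term of the heat trace.
\end{maintwo}

\begin{proof}
The members share their volume $V$ and the number $c_0$. Proposition \ref{energy} bounds the number of singular points by $N=32c_0$, and the curvature integral by $\Lambda=5760\pi^2c_0$. Proposition \ref{noncollapse} provides a common $\kappa$. So the collection lies in $\co$, and Theorem \ref{finite} applies.
\end{proof}

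\end{document}
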